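\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\om}{\omega}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\CPSH}{CPSH}
\DeclareMathOperator{\env}{P}
\DeclareMathOperator{\en}{E}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{thmA}{Theorem A}
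\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{exam}[prop]{Example}

\title[The Calabi problem on non-K\"ahler manifolds]{The Calabi problem on non-K\"ahler manifolds over a non-Archimedean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Monge--Amp\`ere equation, for measures carried by skeleta, on every connected, smooth and proper analytic space over an algebraically closed non-Archimedean field of any characteristic. The space need not be algebraic or K\"ahler, and the reference form need not be closed. This gives a non-Archimedean counterpart of the existence theorem of Tosatti and Weinkove on Hermitian manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The aim of this article is to solve the non-Archimedean Monge--Amp\`ere equation on an arbitrary smooth proper Berkovich space.

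In complex geometry, Yau's theorem~\cite{Yau78} prescribes the volume form of a K\"ahler metric. Most compact complex manifolds are not K\"ahler, but all of them carry a Hermitian form $\om$, and Tosatti and Weinkove~\cite{TW10} proved that any volume form is proportional to $(\om+\ddc\f)^n$ for a suitable $\f$. Since $\om$ is not closed, the proportionality constant is one of the unknowns.

A non-Archimedean Calabi problem was proposed by Kontsevich and Tschinkel~\cite{KT}. For polarized projective varieties over discretely valued fields of residue characteristic zero, it was solved in~\cite{BFJ15,BGJKM20}. That solution relies on global sections of an ample line bundle, and on maximizing an energy functional. A proper analytic space usually has no ample line bundle, and a form that is not closed has no such energy. Both difficulties already occur on Hopf manifolds. We show that they can be overcome by using sections and energy only locally.

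\subsection*{Hermitian forms and the Monge--Amp\`ere equation}
Let $K$ be an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. Let $X$ be a connected, smooth, proper $K$-analytic space of dimension $n\ge1$. We work with the following objects.

\begin{itemize}
\item A \emph{Fubini--Study} (FS) function on an open set $U$ is a function $m^{-1}\log\max_j|f_j|$, where $m\ge1$ and the finitely many $f_j\in\cO(U)$ have no common zero. A function is \emph{PL} if it is locally an $\R$-linear combination of FS functions. It is \emph{psh} if it is locally a uniform limit of locally FS functions. In particular, all psh functions in this paper are finite and continuous.

\item For $x\in X$, let $N_x$ be the space of PL germs at $x$, modulo the germs $h$ such that $\pm h$ are psh. It is ordered by the cone of psh germs, and a PL function $\rho$ defines a section $\ddc\rho\colon x\mapsto[\rho]\in N_x$. A \emph{form} is a section $x\mapsto\theta_x\in N_x$ that can locally be written
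$$
\theta=\sum_j a_j\ddc\rho_j,
$$
a finite sum with $a_j$ continuous and $\rho_j$ FS. It is \emph{closed} if the $a_j$ can be taken constant.

\item A continuous function $\f$ is \emph{$\theta$-psh} if $\f+\rho$ is psh for every locally defined PL function $\rho$ with $\ddc\rho\ge\theta$. We write $\CPSH(\theta)$ for the set of $\theta$-psh functions on $X$. Each of them has a positive Monge--Amp\`ere measure $(\theta+\ddc\f)^n$, see Lemma~\ref{lem:forms}.

\item A form $\om$ is \emph{Hermitian} if, for every form $\theta$, there is $c>0$ such that $\CPSH(\om-c\theta)\ne\emptyset$.

\item If $g=(g_1,\dots,g_n)$ are invertible functions on an open set, the \emph{skeleton} $S(g)$ is the set of points at which $|\sum c_\beta g^\beta|=\max|c_\beta g^\beta|$ for all polynomials $\sum c_\beta T^\beta$ over $K$. A subset of $X$ is \emph{skeletal} if it is a finite union of compact subsets of skeleta.
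\end{itemize}

Finite sets of divisorial (or Abhyankar) points are skeletal, and so are dual complexes of strictly semistable models. Ample line bundles, and K\"ahler structures on formal models, give closed Hermitian forms. A Hopf manifold has none. See \S\ref{sec:examples} for these examples.

\begin{thmA}
The space $X$ carries a Hermitian form. Let $\om$ be any such form, $\mu$ a nonzero positive Radon measure with skeletal support, and $\lambda\in\R$. Then there exist $\f\in\CPSH(\om)$ and $c>0$ such that
$$
(\om+\ddc\f)^n=c\,e^{\lambda\f}\mu.
$$
If $\lambda=0$, the constant $c$ is unique. If $\lambda>0$, there is exactly one solution with $c=1$.
\end{thmA}

The case $\lambda=0$ is the analogue of~\cite{TW10}, and the case $\lambda>0$ that of Cherrier's theorem~\cite{Che87}. When $\om$ is closed and $\lambda=0$, Stokes' formula gives $c\,\mu(X)=\int\om^n$. We thus get in particular existence in the Calabi problem for K\"ahler spaces that are not algebraic. We do not address the uniqueness of $\f$ when $\lambda=0$.

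\subsection*{Envelopes and the minimum principle}
Fix a Hermitian form $\om$, and write $\MA(\f):=(\om+\ddc\f)^n$. Two results take the place of the variational method.

\begin{thmB}
Let $\Sigma$ be either a nonempty skeletal set or $X$ itself, and let $f\in C^0(\Sigma)$. Then
$$
\env_\Sigma(f):=\sup\{\f\in\CPSH(\om)\mid\f\le f\text{ on }\Sigma\}
$$
belongs to $\CPSH(\om)$, and its Monge--Amp\`ere measure is carried by $\{x\in\Sigma\mid\env_\Sigma(f)(x)=f(x)\}$.
\end{thmB}

\begin{thmC}
Let $u,v\in\CPSH(\om)$ and $\kappa\in[0,1)$. The inequality $\MA(u)\le\kappa\MA(v)$ cannot hold on an open set containing all maximum points of $v-u$.
\end{thmC}

Let us describe the two main steps in the proof of Theorem B.

\subsubsection*{Continuity}
In a chart, each point $x$ has an enlargement $x_r$, given by the polydisc of radius $r$ around it. Increasing families of psh functions converge \emph{uniformly} on the set of such points, because their energies converge on a projective compactification of the chart. This yields local regularizations, which we then glue.

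\subsubsection*{Orthogonality}
The form $\om$ is within $\e$ of a closed form, but only on charts that shrink with $\e$, so that a straightforward perturbation argument loses too much. We instead perturb the envelope in an arbitrarily thin neighborhood of a set on which the potentials of $\om$ are pluriharmonic. The error is then bounded by $\e$ times a fixed measure, regardless of the size of the chart.

\subsection*{Relation to other works}
In the projective case, uniqueness is due to Yuan and Zhang~\cite{YZ17}. Besides~\cite{BFJ15,BGJKM20}, existence results appear in~\cite{GJKM19,FGK25} in positive and mixed characteristic under additional hypotheses, and in~\cite{BJ22} over trivially valued fields. Polyhedral and tropical versions of the equation are studied in~\cite{BMP26,APW26}, and the local theory of psh functions in~\cite{CLD,Wu26}. We know of no earlier existence result for forms that are not closed.

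We use the local Monge--Amp\`ere operator of Chambert-Loir and Ducros~\cite{CLD}, and the differentiability theorem of Boucksom, Gubler and Martin~\cite{BGM22}. Several ideas are borrowed as well.
\begin{itemize}
\item The points $x_r$ come from Berkovich's deformation retractions~\cite{Ber90}.
\item Proposition~\ref{prop:uniform} adapts an observation of Boucksom and Jonsson over a trivially valued field~\cite[Theorem C(ii) and \S13]{BJ22}: psh functions are continuous on any set of points whose capacities are bounded below.
\item The gluing follows Richberg~\cite{Ric68} and B\l ocki--Ko\l odziej~\cite{BK07}.
\item The mass count in \S\ref{sec:ortho} is close in spirit to~\cite{WN19}.
\item Theorem C is modeled on the comparison and domination principles of Ko\l odziej--Nguyen~\cite{KN15} and Guedj--Lu~\cite{GL23}.
\end{itemize}

\subsection*{Structure of the paper}
\begin{itemize}
\item Section~\ref{sec:charts} transfers the projective theory to small open subsets of $X$.
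\item Section~\ref{sec:reg} studies the points $x_r$, local envelopes, and skeleta.
\item Section~\ref{sec:forms} develops the calculus of forms and constructs Hermitian ones.
\item Section~\ref{sec:min} proves Theorem C and a compactness property.
\item Sections~\ref{sec:env} and~\ref{sec:solve} prove Theorems B and A, respectively.
\end{itemize}

\subsection*{Notation and conventions}
\begin{itemize}
\item Smoothness is meant as in~\cite{Ber93}, so smooth spaces have no boundary. Their $K$-points are dense.
\item We normalize the logarithm so that $\Q\subset\log|K^\times|$.
\item Varieties are integral, and metrics on line bundles are written additively.
\item We write $\|\cdot\|$ for the sup-norm, and $|s|=\max_j|s_j|$ for a tuple $s$.
\end{itemize}

\section{Plurisubharmonic functions in charts}\label{sec:charts}
In this section we show that a psh function on $X$ is locally the restriction of a semipositive metric on a projective variety.

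\subsection{The projective case}
By~\cite[\S5.6]{CLD}, functions $v_1,\dots,v_n$ that are locally uniform limits of FS functions define a positive Radon measure $\ddc v_1\wedge\dots\wedge\ddc v_n$. This construction is local, symmetric and multilinear.

Let $L$ be an ample line bundle on an $n$-dimensional projective variety $W$. An \emph{FS metric} on $L$ is a metric $m^{-1}\log\max_j|s_j|$, where the $s_j\in H^0(W,mL)$ have no common zero. Denote by $\cP(L)$ the set of uniform limits of FS metrics. We use the following facts.

\begin{itemize}
\item[(P1)] Rational multiples of differences of FS metrics are dense in $C^0(W^\an)$, see~\cite{Gub98,BE21}.
\item[(P2)] A metric that is locally FS belongs to $\cP(L)$. Indeed, it is a semipositive model metric, these being local notions~\cite[\S\S2--3]{GM19}, and such metrics lie in $\cP(L)$ by~\cite[\S7]{BE21}.
\item[(P3)] Mixed Monge--Amp\`ere measures of metrics in $\cP(L)$ have mass $(L^n)$, and are weakly continuous under uniform convergence. There is a functional $\en$ on $\cP(L)$ with
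$$
\en(\p)-\en(\f)=\sum_{j=0}^n\int(\p-\f)(\ddc\p)^j\wedge(\ddc\f)^{n-j}.
$$
See~\cite[\S\S8--9]{BE21}.
\item[(P4)] Let $h$ be a continuous metric, and suppose that $\f$ is the largest element of $\cP(L)$ below $h$. Then $(\ddc\f)^n=0$ on $\{\f<h\}$.
\end{itemize}

Property (P4) follows from~\cite[Theorem A]{BGM22}. That theorem states that, for $\f\in\cP(L)$ and $f$ continuous, the relative volume of $\f+sf$ and $\f$ has derivative $\int f(\ddc\f)^n$ at $s=0$. Take $f=h-\f$. For $s\in[0,1]$, the metrics $\f+sf$ all induce the same sup-norm on $H^0(W,mL)$, so the relative volume vanishes.

\begin{lem}\label{lem:locglob}
A continuous metric $\f$ on $L$ that is psh in local trivializations belongs to $\cP(L)$.
\end{lem}
\begin{proof}
Choose a finite open cover $(U_\alpha)$ such that $\f|_{U_\alpha}$ is a uniform limit of locally FS metrics. By (P1), there are FS metrics $\p_\alpha$ on $L$ and $c>0$ such that the compact set $\{\p_\alpha\ge\max_\beta\p_\beta-c\}$ lies in $U_\alpha$.

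Given a small rational $\eta>0$, pick locally FS metrics $\f_\alpha$ on $U_\alpha$ with $|\f_\alpha-\f|<c\eta/3$. Set $\f':=\max_\alpha\{(1-\eta)\f_\alpha+\eta\p_\alpha\}$, where at each point we use only the terms that are defined there. The term of index $\alpha$ is not maximal outside the above compact set. Thus $\f'$ is locally FS, and lies in $\cP(L)$ by (P2). Finally, $\f'\to\f$ uniformly as $\eta\to0$.
\end{proof}

\subsection{Charts}
\begin{defi}
A \emph{chart} consists of a smooth closed subvariety $Y\subset\A^N$ with coordinates $z$, an \'etale map $t\colon Y\to\A^n$, a function $\tau=\max\{\log|z|,-b\}$ with $b\in\Q_{>0}$, and an open immersion into $X$ of a neighborhood of $\bar V:=\{\tau\le0\}\subset Y^\an$. We denote the chart by $V:=\{\tau<0\}$.
\end{defi}

\begin{lem}
Every $x\in X$ lies in charts $V$ with $\bar V$ arbitrarily small.
\end{lem}
\begin{proof}
The germ $(X,x)$ is \'etale over a germ $(\A^{n,\an},y)$, and is determined by the finite separable extension $\cH(x)/\cH(y)$, see~\cite[Theorem 3.4.1]{Ber93}. By Krasner's lemma, this extension is defined by a polynomial whose coefficients are rational functions regular at $y$. Hence $(X,x)$ is a germ of $Y^\an$, with $Y$ affine and \'etale over $\A^n$.

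A basic neighborhood of $x$ is defined by finitely many inequalities $|f|<1$ or $|g|>1$, with $f,g\in\cO(Y)$. Invert the functions $g$. Then take as coordinates $z$ the functions $f$ and $1/g$, multiplied by constants of absolute value slightly larger than $1$, together with small multiples of generators of $\cO(Y)$.
\end{proof}

Truncating and rescaling $-\tau$ gives, for each $x\in V$, a PL function $\chi\colon X\to[-1,0]$ that vanishes near $x$ and equals $-1$ outside a compact subset of $V$. We call such a function a \emph{bump function} for $V$.

Let $\bar Y$ be the closure of $Y$ in $\mathbb P^N$. We identify metrics on $\cO_{\bar Y}(A)$ with their local weights on $Y^\an$.

\begin{lem}\label{lem:extend}
Let $M,\delta>0$, and let $A>2M/\delta$ be an integer. If $v$ is psh on $V$ and $|v|\le M$, then
$$
\tilde v:=\max\{v,A(\tau+\delta)\}\ \text{ on }V,\qquad\tilde v:=A(\tau+\delta)\ \text{ on }\{\tau>-\delta/2\}
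$$
defines an element of $\cP(\cO_{\bar Y}(A))$, equal to $v$ on $\{\tau\le-2\delta\}$.
\end{lem}
\begin{proof}
The two formulas agree on the overlap, and $\tau$ is an FS metric on $\cO_{\bar Y}(1)$. Lemma~\ref{lem:locglob} thus applies.
\end{proof}

Any psh function on $V$ is bounded on slightly smaller charts. It is therefore a uniform limit, on compact subsets of $V$, of FS functions defined by elements of $\cO(Y)$. It follows that psh functions are stable under locally uniform limits, and, by (P3), that their mixed Monge--Amp\`ere measures are weakly continuous along such limits.

\subsection{Comparison}
The next lemma follows the classical pattern of~\cite{BT82}.

\begin{lem}\label{lem:BT}
Let $p,q$ be psh on a chart $V$, and let $T$ be a product of $n-1$ factors $\ddc v_i$ with $v_i$ psh.
\begin{itemize}
\item[(i)] If $p=q$ outside a compact set $F\subset V$, then $\int_F\ddc p\wedge T=\int_F\ddc q\wedge T$.
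\item[(ii)] If $\Omega:=\{p<q\}\Subset V$, then $\int_\Omega\ddc q\wedge T\le\int_\Omega\ddc p\wedge T$. In particular, $\int_\Omega(\ddc q)^n\le\int_\Omega(\ddc p)^n$.
\item[(iii)] If $p\le q$, then $(\ddc p)^n\le(\ddc q)^n$ on $\{p=q\}$.
\end{itemize}
Assertions (i) and (ii) also hold for metrics in $\cP(L)$ on a projective variety.
\end{lem}
\begin{proof}
Assertion (i) follows from Lemma~\ref{lem:extend}, locality, and the total mass formula in (P3). For (ii), apply (i) to $p$ and $\max\{p,q-\e\}$. This gives $\int_{\{q-p>\e\}}\ddc q\wedge T\le\int_\Omega\ddc p\wedge T$, and we let $\e\to0$. For (iii), locality gives $(\ddc\max\{p+\e,q\})^n\ge\mathbf 1_{\{p=q\}}(\ddc p)^n$, and we again let $\e\to0$.
\end{proof}

\section{Regularization by polydiscs}\label{sec:reg}
Throughout this section, $V$ is a chart. We introduce an analogue of the sup-convolution, and show that it makes increasing limits uniform.

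\subsection{The points $x_r$}\label{sec:xr}
The \'etale coordinates $t$ give a Taylor homomorphism $f\mapsto\sum_\beta f_\beta s^\beta$ from $\cO(Y)$ to $\cO(Y)[\![s_1,\dots,s_n]\!]$. By the implicit function theorem, there is $r_0>0$ such that these series converge on $\bar V\times\{|s|\le r_0\}$. They define an analytic map $a(x,s)$ with
$$
a(x,0)=x,\qquad t(a(x,s))=t(x)+s.
$$
After decreasing $r_0$, we also have $\tau(a(x,s))=\tau(x)$. For $x\in\bar V$ and $0\le r\le r_0$, define $x_r\in\bar V$ by
$$
|f|(x_r):=\max_\beta|f_\beta|(x)\,r^{\beta_1+\dots+\beta_n}.
$$
Then $x_0=x$, $\tau(x_r)=\tau(x)$, and $(x,r)\mapsto x_r$ is continuous. If $x$ is a $K$-point, $x_r$ is the Gauss point of the polydisc $B(x,r):=a(x,\{|s|\le r\})$.

For a function $v$, set $v_r(x):=v(x_r)$. If $v$ is continuous on $\bar V$, then $v_r\to v$ uniformly as $r\to0$. If $v$ is psh on $V$, then:
\begin{itemize}
\item $v_r$ is psh on $V$, and $v_r\ge v$;
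\item $v_r(x)$ is an increasing, convex function of $\log r$;
\item $v_r(x)=\max_{B(x,r)}v$ for each $K$-point $x$.
\end{itemize}
These properties are clear for FS functions defined by elements of $\cO(Y)$, and they pass to uniform limits.

From now on, $r\in|K^\times|$ and $r<r_0$. For a $K$-point $x\in V$, set $g_{x,r}:=\log\max\{|t-t(x)|,r\}$. This is the pullback of a standard FS metric on $\mathbb P^n$ by the map $t$, which is an isomorphism near $x_r$. Hence
\begin{equation}\label{equ:atom}
(\ddc g_{x,r})^n\ge\delta_{x_r}.
\end{equation}

The regularizations attached to two charts are asymptotically equal.

\begin{lem}\label{lem:twocharts}
Let $V,V'$ be charts, $\rho\in C^0(\bar V)$, $\rho'\in C^0(\bar V')$, and let $F\subset V\cap V'$ be compact. Let $\cF\subset C^0(X)$ be a bounded family such that $\f+\rho$ is psh on $V$ and $\f+\rho'$ is psh on $V'$, for all $\f\in\cF$. Set $R_r\f:=(\f+\rho)_r-\rho$, and define $R'_r\f$ in the same way using $V'$. Then $R_r\f-R'_r\f\to0$ as $r\to0$, uniformly on $F$ and uniformly in $\f\in\cF$.
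\end{lem}
\begin{proof}
By density, it suffices to work with the $K$-points $x$ of a compact neighborhood of $F$ in $V\cap V'$. For $s$ in a small polydisc independent of $x$, we have $a(x,s)\in V'$. The function $s':=t'(a(x,s))-t'(x)$ is uniformly bounded there and vanishes at $s=0$, so $|s'|\le C|s|$ with a uniform $C>1$. By uniqueness of lifts along $t'$, we have $a(x,s)=a'(x,s')$. Thus $B(x,r)\subset B'(x,Cr)$ for small $r$, and
$$
(\f+\rho')(x_r)\le(\f+\rho')(x'_{Cr})\le(\f+\rho')(x'_r)+\frac{2\|\f+\rho'\|\log C}{\log(r'_0/r)},
$$
by convexity in $\log r$. Since $(\rho-\rho')(x_r)\to(\rho-\rho')(x)$ uniformly, we get $R_r\f\le R'_r\f+o(1)$. We conclude by symmetry.
\end{proof}

\subsection{Increasing families}
\begin{prop}\label{prop:uniform}
Let $(v_i)$ be an increasing, uniformly bounded net of psh functions on $V$. For each fixed $r$, the net $((v_i)_r)$ converges uniformly on compact subsets of $V$. In particular, $(\sup_iv_i)_r$ is continuous and psh.
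\end{prop}
\begin{proof}
Fix $\delta>0$, and let $M$ bound all the functions $|v_i|$ and $|g_{x,r}|$ on $V$. Extend them to $\bar Y$ by Lemma~\ref{lem:extend}. The net $\en(\tilde v_i)$ is increasing and bounded, hence Cauchy.

Let $i\le j$, and set $\f:=\tilde v_i\le\p:=\tilde v_j$. Suppose that $(\p-\f)(x_r)>(4M+1)\e$ for some $\e\in(0,1)$ and some $K$-point $x$ with $\tau(x)<-2\delta$. Put
$$
\f':=(1-\e)\p+\e\tilde g_{x,r}-(2M+1)\e.
$$
Since $|\tilde g_{x,r}-\p|\le2M$, we have $x_r\in\{\f<\f'\}\subset\{\p-\f>\e\}$. By~\eqref{equ:atom}, Lemma~\ref{lem:BT}~(ii) and (P3),
$$
\e^n\le\int_{\{\f<\f'\}}(\ddc\f')^n\le\int_{\{\f<\f'\}}(\ddc\f)^n\le\e^{-1}\int(\p-\f)(\ddc\f)^n\le\e^{-1}\left(\en(\p)-\en(\f)\right).
$$
For a given $\e$, this is impossible when $i$ is large. For such $i$, we thus have $0\le(v_j-v_i)_r\le(4M+1)\e$ at the $K$-points of $\{\tau<-2\delta\}$, and hence on all of this open set.
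\end{proof}

\begin{cor}\label{cor:locenv}
Let $v\in C^0(\bar V)$ be psh on $V$, and let $h\ge0$ be continuous with compact support in $V$. The supremum $w$ of the psh functions on $V$ that lie below $v+h$ is psh, and $(\ddc w)^n=0$ on $\{w<v+h\}$.
\end{cor}
\begin{proof}
The competitors above $v$ form a bounded increasing net. By Proposition~\ref{prop:uniform}, $w_r$ is psh. We have $w\le w_r\le(v+h)_r\le v+h+o(1)$ uniformly, and hence $w_r-o(1)\le w$. Thus $w_r\to w$ uniformly, and $w$ is psh.

Choose $\delta$ with $\supp h\subset V_1:=\{\tau<-2\delta\}$, and extend $v$ and $w$ using the same integer $A$. Suppose $\f\in\cP(\cO_{\bar Y}(A))$ satisfies $\f\le\tilde v+h$. The function equal to $\max\{\f,v\}$ on $V_1$, and to $v$ on $V\setminus\supp h$, is then a competitor. Thus $\f\le\tilde w$, and we conclude by (P4).
\end{proof}

\subsection{Skeleta}
\begin{lem}\label{lem:skeleton}
Every point $x$ of a skeleton $S(g)$ lies in arbitrarily small charts $V$ such that:
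\begin{itemize}
\item[(i)] for $r$ small enough, $y_r=y$ for all $y\in S(g)\cap V$;
\item[(ii)] any uniformly bounded family of psh functions on $V$ is equicontinuous on $S(g)\cap V$.
\end{itemize}
\end{lem}
\begin{proof}
Start with any chart at $x$, and choose rational functions $t_j$ on $Y$ with $|t_j-g_j|<|g_j|$ at $x$. Then $S(t)=S(g)$ near $x$. In particular, $x$ lies over the generic point of $Y$. After adding small multiples of the original coordinates, we may assume $dt_1\wedge\dots\wedge dt_n\ne0$. We can thus choose a chart whose \'etale map is $t\colon Y\to\mathbb G_m^n$, and on which $S(t)=S(g)$.

If $y\in S(t)\cap V$ and $r\le\min_j\inf_{\bar V}|t_j|$, then $t(y_r)=t(y)$. The continuous path $r\mapsto y_r$ thus stays in a finite fiber of $t$, which proves (i).

We turn to (ii). By Lemma~\ref{lem:extend}, it suffices to prove that the functions $D^{-1}\log|f|$ are equicontinuous on $S(t)$. Here $D\ge1$, and $f$ ranges over the polynomials in $z$ of degree at most $D$ that are nonzero on $Y$.

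Choose $0\ne Q\in K[t]$ such that all $Qz_j$ are integral over $K[t]$, and let $d:=[K(Y):K(t)]$. The characteristic polynomial of $Q^Df$ over $K(t)$ has coefficients in $K[t]$, of degree $O(D)$. On $S(t)$, the logarithm of the absolute value of a nonzero coefficient is an $O(D)$-Lipschitz function of $\xi:=(\log|t_j|)_j\in\R^n$. By the theory of Newton polygons, $D^{-1}\log|f|$ is therefore equal, at each point of $S(t)$, to one of $d$ functions of $\xi$ that are Lipschitz with a uniform constant.

The skeleton $S(t)$ is piecewise linear~\cite{Duc12}, hence locally connected. On a connected subset where $\xi$ oscillates by at most $\e$, the continuous function $D^{-1}\log|f|$ takes values in a union of $d$ intervals of length $O(\e)$. Its oscillation is thus $O(\e)$.
\end{proof}

\section{Hermitian forms}\label{sec:forms}
We now return to the global setting. Computations with forms are reduced to the closed case by freezing their coefficients.

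\subsection{Products of forms}
We say that the expression $\theta+\ddc\f$ is \emph{positive} if $\f$ is $\theta$-psh. It is clear that $\theta$-psh functions are stable under finite maxima and uniform limits.

\begin{lem}\label{lem:forms}
\begin{itemize}
\item[(i)] If $\theta=\sum a_j\ddc\rho_j$ with $\rho_j$ FS, then $\f$ is $\theta$-psh iff $\f+\sum(a_j(x)+\e)\rho_j$ is psh near $x$, for all $x$ and all $\e>0$. In particular, sums of positive expressions are positive.
\item[(ii)] Multilinear expansion attaches to any $n$ positive expressions a positive Radon measure $\bigwedge_i(\theta_i+\ddc\f_i)$. It is independent of the presentations of the $\theta_i$, and weakly continuous under uniform convergence of the $\f_i$.
\end{itemize}
\end{lem}
\begin{proof}
The condition in (i) is necessary, since $\sum(a_j(x)+\e)\ddc\rho_j\ge\theta$ near $x$. Assume that it holds, and that $\ddc\rho\ge\theta$ on an open set $U$. Then $\f+\rho+\e\sum\rho_j$ is psh near every point of $U$, and we let $\e\to0$.

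For (ii), write locally $\theta_i=\sum_ja_{ij}\ddc\rho_j$ with bounded coefficients. For $C$ large, $p_i:=\f_i+C\sum\rho_j$ is psh. The expansion is a combination, with continuous coefficients, of mixed measures of the $p_i$ and $\rho_j$. This gives weak continuity. All these mixed measures are dominated by $\nu:=(\ddc(\sum p_i+\sum\rho_j))^n$.

Fix $\e\in(0,1)$. Near a given point $x$, the expansion differs by at most $C'\e\nu$ from each of
$$
\bigwedge_i\ddc\Big(\f_i+\sum_j(a_{ij}(x)+\e)\rho_j\Big)\quad\text{and}\quad\bigwedge_i\ddc\Big(\f_i+\sum_ja_{ij}(x)\rho_j\Big),
$$
where $C'$ is independent of $x$ and $\e$. The first measure is positive, and the germ of the second depends only on the $\f_i$ and the $(\theta_i)_x$. Inequalities between Radon measures can be checked locally, so (ii) follows by letting $\e\to0$.
\end{proof}

\begin{lem}\label{lem:cover}
For any form $\om$, there is a form $\theta\ge0$ with the following property. For each $\e>0$, there are finitely many charts $V_\alpha$, bump functions $\chi_\alpha$ for them, and PL functions $\rho_\alpha$ defined near $\bar V_\alpha$, such that
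$$
\max_\alpha\chi_\alpha=0\ \text{ on }X\qquad\text{and}\qquad\om\le\ddc\rho_\alpha\le\om+\e\theta\ \text{ on }V_\alpha.
$$
\end{lem}
\begin{proof}
Cover $X$ by finitely many open sets $U_i$ on which $\om=\sum_ja_{ij}\ddc\rho_{ij}$. Choose continuous functions $b_i\ge0$ with compact support in $U_i$ and $\max_ib_i>2$, and set $\theta:=\sum_{i,j}b_i\ddc\rho_{ij}$. If $b_i(x)>2$, then $\sum_j(a_{ij}(x)+\e)\rho_{ij}$ satisfies the required inequalities near $x$. We conclude by compactness.
\end{proof}

The same construction shows that any finite collection of forms is dominated by a nonnegative form.

\subsection{Existence and examples}\label{sec:examples}
\begin{prop}\label{prop:herm}
Let $\om$ be a form. Assume that for each $x\in X$ there are a chart $V$ and $\f,\f'\in\CPSH(\om)$ such that $\f(x)>\f'(x)$ and $\{\f\ge\f'\}\subset V$. Then $\om$ is Hermitian. Such a form $\om$ always exists.
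\end{prop}
\begin{proof}
Let $\theta$ be a form, which we may assume nonnegative. Near $x$, we have $\theta\le\ddc\sigma$ for some FS function $\sigma=m^{-1}\log\max|f_j|$. Replacing the $f_j$ by rational functions on $Y$ that are close to them in $\cH(x)$ does not change the germ of $\sigma$. Clearing denominators, and adjoining a small constant function to the $f_j$, does not change the germ of $\ddc\sigma$. We may thus assume that $\sigma$ is FS on all of $Y^\an$.

For $c>0$ small, the function $\max\{\f+c\sigma,\f'\}$ on $V$ equals $\f'$ outside a compact set. It therefore extends to a function in $\CPSH(\om)$, which is $(\om-c\theta)$-psh near $x$. By compactness, an average of finitely many such functions is $(\om-c'\theta)$-psh on $X$, for some $c'>0$.

For the last assertion, choose finitely many bump functions with $\max_\alpha\chi_\alpha=0$, and a form $\om\ge0$ that dominates all $-\ddc\chi_\alpha$. We can then take $\f=\chi_\alpha$ and $\f'=-1/2$.
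\end{proof}

The following examples are not used in the proofs.

\begin{exam}
If $X$ is projective and $\phi$ is an FS metric on an ample line bundle $L$, then $\om=\ddc\phi$ is Hermitian, by (P1). Lemma~\ref{lem:locglob} gives $\phi+\CPSH(\om)=\cP(L)$.
\end{exam}

\begin{exam}
Let $\fX$ be a formal model of $X$, and let $D_i$ be the irreducible components of its special fiber. Consider a K\"ahler structure in the manner of~\cite{KT,Yu18}: vertical $\R$-Cartier divisors $A_i$ such that $A_i|_{D_i}$ is ample and $A_i-A_j$ is numerically trivial on $D_i\cap D_j$. Write $\f_A$ for the model function of a vertical divisor $A$.

Let $A$ be Cartier, $\fa$ a vertical coherent ideal, and $Z$ a closed subset of the special fiber such that $(\fa\otimes\cO(A))|_Z$ is globally generated. Then $\rho:=\f_A+\log|\fa|$ is locally FS on the open set $\red^{-1}(Z)$. To see this near a point $x$, lift generating sections to each member of a finite affine cover that contains $\red(x)$. The lifts compute $\rho$, by Nakayama's lemma, and two lifts of the same section differ by less than $e^\rho$ at $x$. It thus suffices to approximate them in $\cH(x)$ by analytic germs.

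It follows that $\pm(\f_{A_i}-\f_{A_j})+\e\f_{A_i}$ is psh on $\red^{-1}(D_i\cap D_j)$ for all $\e>0$. The $\ddc\f_{A_i}$ therefore glue to a closed form $\om$. It also follows that a small multiple of each $\log|\fa|$ is $\om$-psh. These functions span a dense subspace of $C^0(X)$ by~\cite{Gub98}, so $\om$ is Hermitian.
\end{exam}

\begin{exam}
The Hopf manifold $X=(\A^n\setminus0)^\an/q^\Z$, with $n\ge2$ and $\log|q|=1$, has no closed Hermitian form. Set $\ell:=\log|z|$ and $\chi_k:=\max\{1-|\ell-k|,0\}$, so that $\sum\chi_k=1$ and $\sum k\chi_k=\ell$. Let $\om$ be closed, $\p\in\CPSH(\om)$ and $T:=(\om+\ddc\p)^{n-1}$. Integration by parts~\cite{CLD} on the cover gives
$$
\int_X\ddc\ell\wedge T=\int\chi_0\ddc\ell\wedge T=\int\ell\ddc\chi_0\wedge T=\int_X\sum_k(\ell-k)\ddc\chi_k\wedge T=-\int_X\ddc\ell\wedge T.
$$
This integral thus vanishes. If $\om$ were Hermitian, we could make $\om+\ddc\p$ dominate a positive multiple of $\ddc\max\{\ell,0\}$ near the Gauss point, and the integral would be positive.
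\end{exam}

\section{The minimum principle and compactness}\label{sec:min}
From now on, $\om$ is a Hermitian form. We fix $\theta$ as in Lemma~\ref{lem:cover}, together with $c_0>0$ and $\p\in\CPSH(\om-c_0\theta)$. For any given cover as in that lemma, the Hermitian condition also provides $c_1>0$ and a function $\p'$ such that
\begin{equation}\label{equ:psiprime}
\p'+c_1\chi_\alpha\in\CPSH(\om)\quad\text{for all }\alpha.
\end{equation}

\subsection{Proof of Theorem C}
Suppose that $\MA(u)\le\kappa\MA(v)$ on an open set $G$ that contains the maximum points of $v-u$. Pick $\gamma>0$ such that $\{v-u\ge\max(v-u)-\gamma\}\subset G$. Choose $\eta\in(0,1/2)$, and then $\e>0$, such that
\begin{equation}\label{equ:small}
\eta\|\p-v\|<\gamma/8\qquad\text{and}\qquad\kappa(1-2\eta)^{-n}+\frac{n\e}{c_0\eta}<1.
\end{equation}
Apply Lemma~\ref{lem:cover} with this $\e$, take $\p',c_1$ as in~\eqref{equ:psiprime}, and choose $\eta'\in(0,\eta]$ with $\eta'(\|\p'-v\|+c_1)<\gamma/8$. Set
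$$
v_0:=(1-\eta-\eta')v+\eta\p+\eta'\p'.
$$
Let $m:=\max(v_0-u)$, and choose $\alpha$ such that $\chi_\alpha$ vanishes at some point where this maximum is attained. On $V_\alpha$, consider the psh functions
$$
p:=u+\rho_\alpha,\qquad q:=v_0+\eta'c_1(\chi_\alpha+\tfrac12)+\rho_\alpha-m.
$$
The open set $\Omega:=\{p<q\}$ is nonempty. It is contained in $\{\chi_\alpha>-1/2\}\Subset V_\alpha$. It is also contained in $G$, because $\|v_0-v\|<\gamma/4$ and $\eta'c_1<\gamma/8$.

We claim that $M:=\int_\Omega(\ddc p)^n$ is positive. Pick a $K$-point $y\in\Omega$ and $r$ such that $y_r\in\Omega$, and set $g:=g_{y,r}-\sup_{V_\alpha}g_{y,r}$. For small $b>0$, we have $y_r\in\{p<q+bg\}\subset\Omega$. Lemma~\ref{lem:BT}~(ii) and~\eqref{equ:atom} then give $M\ge b^n$.

By construction, $\ddc q$ dominates both $(1-2\eta)(\om+\ddc v)$ and $c_0\eta\,\theta$. Moreover, $\ddc p$ is the sum of $\om+\ddc u$ and of the form $\ddc\rho_\alpha-\om$, which lies between $0$ and $\e\theta$. By Lemma~\ref{lem:forms}, we get on $\Omega$
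$$
(\ddc p)^n\le\MA(u)+n\e\,\theta\wedge(\ddc p)^{n-1}\le\kappa(1-2\eta)^{-n}(\ddc q)^n+\frac{n\e}{c_0\eta}\ddc q\wedge(\ddc p)^{n-1}.
$$
By Lemma~\ref{lem:BT}~(ii), both $(\ddc q)^n$ and $\ddc q\wedge(\ddc p)^{n-1}$ have mass at most $M$ on $\Omega$. This contradicts~\eqref{equ:small}.\qed

\begin{cor}\label{cor:dom}
For all $u,v\in\CPSH(\om)$, the measure $\MA(u)$ is nonzero, and $v-u$ attains its maximum on $\supp\MA(u)$.
\end{cor}
\begin{proof}
Apply Theorem C with $\kappa=0$ to the complement of $\supp\MA(u)$.
\end{proof}

\subsection{Compactness on skeletal sets}
\begin{prop}\label{prop:compact}
Let $\Sigma$ be skeletal. The restrictions to $\Sigma$ of the functions $\f\in\CPSH(\om)$ with $\sup_X\f=0$ form a relatively compact subset of $C^0(\Sigma)$.
\end{prop}

\begin{lem}\label{lem:harnack}
For each $x\in\Sigma$, the values $\f(x)$ of these functions are bounded.
\end{lem}
\begin{proof}
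Suppose that $\sup\f_j=0$ and $\f_j(x)\to-\infty$. On each small chart, fix a bounded PL function $\rho\le0$ with $\ddc\rho\ge\om$. Then $v_j:=\f_j+\rho\le0$ is psh.

Cover $X$ by finitely many affinoid domains of the form $\{\tau\le-\delta\}$ in such charts. On each of them, $v_j$ is a uniform limit of FS functions, and hence attains its maximum on the finite Shilov boundary. After passing to a subsequence, we thus find $y\in X$ such that $\f_j(y)$ is bounded. Then $v_j(y_r)$ is bounded as well. On the other hand, $v_j(x_r)\to-\infty$ in a chart given by Lemma~\ref{lem:skeleton}.

Extend scalars to a complete algebraically closed field containing $\cH(x)$ and $\cH(y)$. The space $X$ remains connected, and the $v_j$ remain psh. The points $x,y$ lift to rational points, whose enlargements map to $x_r,y_r$. We may thus assume that $x$ and $y$ are $K$-points, with $v_j(x_r)\to-\infty$ and $v_j(y_r)$ bounded.

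Call a $K$-point $z$ \emph{low} if $\f_j\to-\infty$ uniformly near $z$. Recall that $v_j(z_r)=\max_{B(z,r)}v_j$ is increasing, convex in $\log r$, and nonpositive. Hence, in any chart and for any $r<r_0$, the point $z$ is low iff $v_j(z_r)\to-\infty$. Thus $x$ is low and $y$ is not.

By~\cite[Theorem 4.1.1]{Ber07}, any two $K$-points of a connected analytic space without boundary can be joined by a chain of images of connected smooth curves. We apply this to connected open subsets of charts. Since $X$ is connected, we may assume that $x$ and $y$ are images of $K$-points under a morphism $\gamma\colon C\to V$, with $V$ a chart and $C$ a connected smooth curve.

The functions $s_j:=(v_j)_r\circ\gamma\le0$ are psh on $C$. They are constant on the preimages of $B(x,r)$ and of $B(y,r)$. There are thus points $\xi,\xi'\in C$ of type $2$ such that $s_j(\xi)\to-\infty$ and $s_j(\xi')$ is bounded.

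Choose an affinoid domain of $C$ whose interior contains a path from $\xi'$ to $\xi$, and a skeleton of this domain that contains the path. On this finite graph, $s_j$ is convex along edges, and its outgoing slopes at each interior vertex have nonnegative sum~\cite{Thu05}. Suppose that $s_j$ is bounded at an interior vertex. The outgoing slopes there are bounded above, since $s_j\le0$ is convex along edges. They are hence bounded below too, and $s_j$ is bounded at all adjacent vertices. Moving along the path, we find that $s_j(\xi)$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
We may assume that $\Sigma$ is a compact subset of $S(g)\cap V$, with $V$ as in Lemma~\ref{lem:skeleton}, and that $\om\le\ddc\rho$ for a bounded PL function $\rho\le0$ on $V$.

Suppose that $\sup\f_j=0$ and $M_j:=-\min_\Sigma\f_j\to\infty$. The functions $\max\{(\f_j+\rho)/M_j,-1\}$ are equicontinuous on $\Sigma$, by Lemma~\ref{lem:skeleton}~(ii). They tend to $0$ pointwise there, by Lemma~\ref{lem:harnack}, and hence uniformly. This is absurd, as their minimum on $\Sigma$ is $-1$.

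The family is thus uniformly bounded on $\Sigma$. Applying Lemma~\ref{lem:skeleton}~(ii) to $\max\{\f+\rho,-C\}$, with $C$ large, shows that it is equicontinuous. We conclude by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Envelopes}\label{sec:env}
This section is devoted to the proof of Theorem B. We write $u:=\env_\Sigma(f)$.

\subsection{Continuity}
Fix $\f_0\in\CPSH(\om)$ with $\f_0\le f$ on $\Sigma$, and let $\cF$ be the family of competitors above $\f_0$. It is stable under finite maxima, and $u=\sup\cF$. It is uniformly bounded: this is obvious if $\Sigma=X$, and follows from Lemma~\ref{lem:harnack} otherwise.

Let $\e>0$. Take a cover as in Lemma~\ref{lem:cover}, and $\p',c_1$ as in~\eqref{equ:psiprime}. Choose compact sets $F_\alpha\subset V_\alpha$ whose interiors contain the closures of the sets $\{\chi_\alpha>-1\}$. On $V_\alpha$, set
$$
u_{\alpha,r}:=(u+\rho_\alpha)_r-\rho_\alpha\ge u.
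$$
By Proposition~\ref{prop:uniform}, $u_{\alpha,r}+\rho_\alpha$ is psh. Thus $u_{\alpha,r}$ is $(\om+\e\theta)$-psh.

Given $\eta\in(0,1)$, we claim that for $r$ small enough
\begin{equation}\label{equ:close}
|u_{\alpha,r}-u_{\beta,r}|\le\eta/2\ \text{ on }F_\alpha\cap F_\beta,\qquad u_{\alpha,r}\le f+\eta\ \text{ on }\Sigma\cap F_\alpha,\qquad\|u_{\alpha,r}\|\le\|u\|+1.
\end{equation}
The first inequality is Lemma~\ref{lem:twocharts}. The third follows from the continuity of $\rho_\alpha$. If $\Sigma=X$, the second follows from the continuity of $f+\rho_\alpha$. If $\Sigma$ is skeletal, write it as a finite union of compact pieces, each lying in a chart given by Lemma~\ref{lem:skeleton}. On such a piece, regularizing in that chart does not change $u$. Lemma~\ref{lem:twocharts} thus gives $u_{\alpha,r}\le u+o(1)$ on $\Sigma\cap F_\alpha$, which proves the claim.

Now set
$$
w(x):=\max\{u_{\alpha,r}(x)+\eta\chi_\alpha(x)\mid x\in F_\alpha\}.
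$$
Near the boundary of $F_\alpha$ we have $\chi_\alpha=-1$, so the term of index $\alpha$ is not maximal there, by~\eqref{equ:close}. Locally, $w$ is therefore the maximum of finitely many of the functions $u_{\alpha,r}+\eta\chi_\alpha$. Further, $w\ge u$ on $X$, and $w\le f+\eta$ on $\Sigma$. Put $a:=\e/c_0$ and $b:=\eta/c_1$. By the choice of $\p$ and $\p'$,
$$
\f:=\frac{w+a\p+b\p'}{1+a+b}\in\CPSH(\om).
$$
Let $\delta>0$. Choosing $\e$, then $\eta$, and then $r$ small enough, we get $\f\ge u-\delta$ on $X$ and $\f\le f+\delta$ on $\Sigma$. The latter implies $\f-\delta\le u$. Thus $\|u-\f\|\le\delta$, and we conclude that $u\in\CPSH(\om)$.

\subsection{Orthogonality}\label{sec:ortho}
Let $\Gamma:=\{x\in\Sigma\mid u(x)=f(x)\}$, a compact set. Consider an open set $U\subset X\setminus\Gamma$ on which $\om=\sum_ja_j\ddc\rho_j$, with $a_j$ bounded and $\rho_j=\log\max_l|f_{jl}|$. The set $U$ is covered by the finitely many relatively closed sets
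$$
Z=\{\rho_j=\log|f_{j,l_j}|\text{ for all }j\},
$$
indexed by the tuples $(l_j)$. It suffices to show that $\MA(u)$ puts no mass on any of them. Set
$$
\nu:=\Big(\ddc\Big(u+C\sum\rho_j\Big)\Big)^n,\qquad C:=\max_j\sup|a_j|+6.
$$
We shall prove that, for each $x\in Z$ and $\e\in(0,1)$, there is a chart $V\ni x$ such that
\begin{equation}\label{equ:goal}
\MA(u)\le4n\e\,\nu\quad\text{on }Z\cap V.
\end{equation}
By inner regularity, the same inequality then holds on all of $Z$, and the result follows by letting $\e\to0$.

Choose $V$ with $\bar V\subset U$, such that the $f_{j,l_j}$ are invertible and $|a_j-a_j(x)|<\e$ on $\bar V$. The functions
$$
v:=u+\sum_j(a_j(x)+\e)\rho_j,\qquad\sigma:=\sum_j\left(\rho_j-\log|f_{j,l_j}|\right)
$$
are psh on $V$. We have $\MA(u)\le(\ddc v)^n$, $\sigma\ge0$, and $\sigma=0$ on $Z\cap V$.

Let $E\subset Z\cap V$ be compact. By (P1) and truncation, there is a function $\chi\colon V\to[0,1]$ with the following properties: it equals $1$ on $E$; its support $F$ is compact and lies in a prescribed neighborhood of $E$; and $\chi=\tau_1-\tau_2$ with $\tau_1,\tau_2$ psh. For $s>0$, set
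$$
h:=\max\{s\chi-4\e\sigma,0\}.
$$
Let $w$ be the envelope of $v+h$ given by Corollary~\ref{cor:locenv}. Thus $v\le w\le v+h$. Put $N:=\{w<v+h\}\subset F$.

\smallskip
\noindent\emph{Step 1: for $s$ small, $E\subset N$.} Consider on $V$ the function
$$
u':=u+(w-v)+2\e\sigma-\tfrac23s=w-\sum_j(a_j(x)-\e)\rho_j-2\e\sum_j\log|f_{j,l_j}|-\tfrac23s.
$$
It is $\om$-psh, since $w$ is psh and $\sum(a_j(x)-\e)\ddc\rho_j\le\om$. On the open set $G:=\{4\e\sigma<s\}\subset V$, we have $u'-u<h-s/6$. Now $\{h\ge s/6\}$ is a compact subset of $G$. Hence the function $u''$, equal to $\max\{u,u'\}$ on $G$ and to $u$ elsewhere, belongs to $\CPSH(\om)$.

We have $u''\le u+s\chi$. As $F$ is disjoint from $\Gamma$, this gives $u''\le f$ on $\Sigma$ when $s$ is small. By definition of $u$, we infer $u'\le u$ on $G$. On $E$, this reads $w-v\le\tfrac23s<s=h$, as desired.

\smallskip
\noindent\emph{Step 2: the mass of $N$.} The functions
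$$
\p_2:=4\e\sigma+s\tau_2,\qquad\p_1:=h+\p_2=\max\{s\tau_1,\p_2\}
$$
are psh. We have $w+\p_2\le v+\p_1$, with equality outside $N$. Lemma~\ref{lem:BT}~(iii) thus gives
$$
(\ddc w)^n\le(\ddc(w+\p_2))^n\le(\ddc(v+\p_1))^n\quad\text{outside }N.
$$
On $N$, we have $(\ddc w)^n=0$ and $(\ddc v)^n\le(\ddc(v+\p_1))^n$. Altogether,
$$
(\ddc w)^n+\mathbf 1_N(\ddc v)^n\le(\ddc(v+\p_1))^n.
$$
Integrate this over $F$. Outside $F$ we have $w=v$ and $\p_1=\p_2$, so Lemma~\ref{lem:BT}~(i) and Step 1 yield
$$
\int_E(\ddc v)^n\le\int_F\Big[(\ddc(v+4\e\sigma+s\tau_2))^n-(\ddc v)^n\Big].
$$
Now let $s\to0$. Both $\ddc\sigma$ and $\ddc(v+4\e\sigma)$ are dominated by $\ddc(u+C\sum\rho_j)$, so the limit of the right-hand side is at most $4n\e\,\nu(F)$. Letting $F$ shrink to $E$ gives $\MA(u)(E)\le4n\e\,\nu(E)$. This proves~\eqref{equ:goal}, and hence Theorem B.\qed

\section{The Monge--Amp\`ere equation}\label{sec:solve}
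We finally prove Theorem A. Hermitian forms exist by Proposition~\ref{prop:herm}, and it remains to treat the equation.

\subsection{Measures with finite support}
Let $\mu=\sum_{j=1}^N\mu_j\delta_{x_j}$, with all $\mu_j>0$ and $\Sigma=\{x_1,\dots,x_N\}$ skeletal. For $s\in\R^N=C^0(\Sigma)$, set $\f_s:=\env_\Sigma(s)$. Then $\|\f_s-\f_{s'}\|\le|s-s'|$. By Theorem B and Corollary~\ref{cor:dom}, $\MA(\f_s)$ is a nonzero measure on $\Sigma$. The probability vectors
$$
p_j(s):=\frac{\MA(\f_s)(\{x_j\})}{\MA(\f_s)(X)},\qquad q_j(s):=\frac{e^{\lambda s_j}\mu_j}{\sum_ie^{\lambda s_i}\mu_i}
$$
are thus continuous in $s$. Moreover, $p_j(s)=0$ whenever $\f_s(x_j)<s_j$.

By Lemma~\ref{lem:harnack}, there is $M>0$ such that $\sup\f<\min_\Sigma\f+M$ for all $\f\in\CPSH(\om)$. Compose the map $s\mapsto s+p(s)-q(s)$ with the nearest point projection onto $[-M,0]^N$. By Brouwer's theorem, the resulting self-map of this cube has a fixed point $s$. At this point,
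$$
p_j\ge q_j\ \text{ if }s_j>-M,\qquad p_j\le q_j\ \text{ if }s_j<0.
$$
If no $s_j$ equals $-M$, then $p\ge q$. If some $s_j$ equals $-M$, then $\f_s<0$ on $X$. An index $i$ with $s_i=0$ would then satisfy $0=p_i\ge q_i>0$, so there is no such index, and $p\le q$.

In both cases $p=q$, since these are probability vectors. In particular all $p_j$ are positive, so that $\f_s(x_j)=s_j$ for all $j$. Hence $\MA(\f_s)=c\,e^{\lambda\f_s}\mu$ for some $c>0$.

\subsection{The general case}
Let $\Sigma:=\supp\mu$, and write $\mu$ as the weak limit of a net of positive measures $\mu_i$ of the same mass, with finite support in $\Sigma$. Solve $\MA(\f_i)=c_ie^{\lambda\f_i}\mu_i$. After changing $c_i$, we may assume $\sup\f_i=0$.

By Proposition~\ref{prop:compact}, we may also assume that $(\f_i)$ converges uniformly on $\Sigma$. Corollary~\ref{cor:dom} gives $\sup_X|\f_i-\f_j|=\sup_\Sigma|\f_i-\f_j|$. Thus $(\f_i)$ converges uniformly on $X$ to some $\f\in\CPSH(\om)$. Then $\MA(\f_i)\to\MA(\f)\ne0$ and $e^{\lambda\f_i}\mu_i\to e^{\lambda\f}\mu$ weakly. Comparing masses shows that $c_i\to c>0$, and we get $\MA(\f)=c\,e^{\lambda\f}\mu$.

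\subsection{Uniqueness}
If $\MA(u)=c\mu$ and $\MA(v)=c'\mu$ with $c<c'$, then $\MA(u)=(c/c')\MA(v)$ on $X$, which contradicts Theorem C. This settles the case $\lambda=0$.

Let $\lambda>0$. Adding a constant to a solution, we can arrange $c=1$. If $u,v$ are two solutions with $c=1$, then $\MA(u)=e^{-\lambda(v-u)}\MA(v)$. If $m:=\max(v-u)$ were positive, we would have $\MA(u)\le e^{-\lambda m/2}\MA(v)$ on $\{v-u>m/2\}$, again contradicting Theorem C. Thus $v\le u$, and $u=v$ by symmetry.\qed

\end{document}
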